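\documentclass[11pt]{article}
\usepackage{fullpage, parskip, amsmath, amssymb, amsthm, algorithm, algpseudocode, hyperref}
\algtext*{EndWhile}\algtext*{EndIf}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\ein}{e_{\mathrm{in}}}
\newcommand{\eout}{e_{\mathrm{out}}}

\title{Polynomial-Time Portfolios for Many Objectives\\ with Application to Robust Shortest Paths and Assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A route or an assignment is often judged by many linear objectives at once, one for each group of users or each scenario. Gupta, Moondra and Singh showed that a small \emph{portfolio} of solutions can approximate every $L_p$ norm of $N$ such objectives, provided that an oracle approximates each single norm. When $N$ is part of the input, good oracles have been missing even for shortest paths. For the $L_\infty$ norm (the robust shortest path problem), polylogarithmic ratios were known only in quasi-polynomial time, and polynomial time gave ratio $n^{\varepsilon}$.

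We give a randomized polynomial-time algorithm with ratio $\mathrm{polylog}(mN)$ on directed graphs with $m$ arcs. It applies to every symmetric monotone norm, and to $k$ disjoint paths, bipartite perfect matchings and asymmetric traveling salesman tours. For each of these problems it yields a portfolio of $O(\log N)$ solutions for all $L_p$ norms. The main tool is a way to round a flow to a random path that does not look at the objectives. It preserves marginals exactly, and every cost that obeys a natural family of cut inequalities is concentrated along the path.
\end{abstract}

\section{Introduction}\label{sec:intro}

Multiobjective optimization is well understood when the objectives are few. For shortest paths and matchings with a constant number $N$ of linear objectives, the whole Pareto frontier can be approximated to any accuracy in randomized polynomial time \cite{PY00}. Questions of equity and robustness lead to a different regime. Consider routing hazardous freight through a region, where $h_i$ is the exposure of neighborhood $i$, or assigning students to schools, where $h_i$ is the travel burden of group $i$. Here $N$ grows with the input, and running times exponential in $N$ are of no use.

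Gupta, Moondra and Singh \cite{GMS25} proposed \emph{portfolios} as a way to handle such problems. Given feasible solutions $\D$ and a class $\mathbf{C}$ of objectives, a set $P \subseteq \D$ is a $\Gamma$-approximate portfolio if it contains a $\Gamma$-approximate solution for each member of $\mathbf{C}$. They showed that logarithmically many solutions suffice for any class that interpolates between the sum and the maximum of $h_1, \ldots, h_N$. Their construction calls an approximation oracle for the individual members of the class, and they designed such an oracle for a facility location problem. This leaves the following question:
\begin{center}
\it Can portfolios with polylogarithmic approximation ratio be computed in polynomial time for paths, assignments and tours, when the number of objectives is unbounded?
\end{center}
We show that they can. To our knowledge this was open even for a single path and the single objective $\max_i h_i$.

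\textbf{Class of functions.} We write $\h = (h_1, \ldots, h_N)$ and consider all objectives $\|\h\|$, where $\|\cdot\|$ is a \emph{symmetric monotone norm}, that is, a norm invariant under permutations and sign changes of the coordinates. Examples are the $L_p$ norms and the norms $\Top_\ell$, which add the $\ell$ largest absolute values.

\textbf{Paths and assignments.} An instance consists of a directed multigraph $G$ with $n$ vertices and $m \ge 2$ arcs, none of the vertices isolated, two vertices $s \neq t$, an integer $k \ge 1$, and rational costs $h_i(e) \ge 0$ for each arc $e$ and each $i \in [N]$. The set $\D$ consists of all unions $F$ of $k$ arc-disjoint $s$--$t$ paths, and $h_i(F) = \sum_{e \in F} h_i(e)$. We assume $\D \neq \emptyset$. Shortest path is the case $k = 1$. Bipartite perfect matching is obtained by joining $s$ and $t$ to the two sides with arcs of cost zero.

\subsection{Technical Results}

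We first state the guarantee for portfolios, and then the rounding theorem behind it.

\subsubsection{Portfolios for Symmetric Monotone Norms.}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that returns a set $P \subseteq \D$ for which the following holds with probability at least $1/2$, where $\Gamma = O(\log^{28}(mN))$. For every $F^* \in \D$ there is an $F \in P$ such that
\[
\|\h(F)\| \le \Gamma \cdot \|\h(F^*)\| \qquad \text{for all symmetric monotone norms } \|\cdot\|.
\]
\end{theorem}

Choosing the best member of $P$ gives an oracle for any one norm. It also gives small portfolios.

\begin{corollary}\label{cor:lp}
A $2\Gamma$-approximate portfolio of size at most $\log_2 N + 2$ for all $L_p$ norms, $1 \le p \le \infty$, can be computed in randomized polynomial time. In particular, robust (min-max) shortest path and robust bipartite perfect matching have polynomial-time polylogarithmic approximations.
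\end{corollary}

The best earlier results we know of give a polylogarithmic ratio in quasi-polynomial time \cite{LXZ24, MOT24, BLR25}, or ratio $n^{\varepsilon}$, up to logarithms, in time $n^{O(1/\varepsilon)}$ \cite{BLR25}. Some logarithmic loss is necessary: neither robust problem can be approximated within $\log^{1-\varepsilon} N$ unless NP has quasi-polynomial-time algorithms \cite{KZ09}. We have not tried to optimize the exponent $28$, and the quasi-polynomial-time algorithms have much smaller exponents.

\subsubsection{Oblivious Rounding of Flows.}

A \emph{layered network} $(V, E)$ has its vertices divided into layers, with arcs going from each layer to the next. The first and last layers are single vertices. The set $E$ also contains two dangling arcs: $\ein$ enters the first vertex and has no tail, and $\eout$ leaves the last vertex and has no head. A \emph{unit flow} is a vector $x \in \R^E_{\ge 0}$ that is conserved at every vertex and has $x_{\ein} = 1$.

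For $a \in \R^E_{\ge 0}$ and $C \subseteq V$, let $a(C)$ be the sum of $a_e$ over the arcs whose head lies in $C$. Let $\delta^{\mathrm{in}}(C)$ be the set of arcs entering $C$. We call $a$ \emph{spread} for $x$ if
\begin{equation}\label{eq:spread}
a \le x, \qquad a_{\eout} = 0, \qquad a(C) \le x(\delta^{\mathrm{in}}(C)) \quad \text{for all } C \subseteq V.
\end{equation}
These constraints are linear in $(x, a)$. They hold with $a_e = c_e x_e$ whenever $c \ge 0$ is a cost vanishing on $\eout$ and $x$ is a mixture of paths that each have $c$-cost at most $1$. The reason is that a path must enter $C$ in order to pay anything there. Our main technical result is an approximate converse, with one mixture that serves all costs at once.

\begin{theorem}\label{thm:rounding}
Let $x$ be a rational unit flow on a layered network. Let $M \ge \max(16, |E|)$ satisfy $x_e \ge 1/M$ for all $e$. In expected time polynomial in $M$ and the bit size of $x$, one can construct a polynomial-size sampler for a random path $W$ from $\ein$ to $\eout$ with the following properties, where $\kappa = O(\log^{24} M)$.
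\begin{enumerate}
\item $\Pr[e \in W] = x_e$ for every arc $e$.
\item For every spread $a$, the path $W$ uses an arc in the support of $a$ with probability at least $a(V)/\kappa$.
\item For every spread $a$ and every integer $j \ge 1$, we have $\Pr\big[\sum_{e \in W} a_e/x_e \ge 5\kappa j^2\big] \le 2^{1-j}$.
\end{enumerate}
\end{theorem}

\emph{Example.} The usual rounding leaves each vertex along an arc chosen in proportion to $x$, and it does not have property 3. Take $w$ layers, each a copy of $\mathbb{Z}_w$, between the first and last vertex. Join position $p$ to positions $p \pm 1$ of the next layer, and let $x$ be uniform. Objective $h_p$ counts the visits to position $p$. The flow $x$ is a mixture of $2w$ straight diagonals, each of which has cost $1$ in every objective. The usual rounding is a simple random walk, and it returns to its starting position $\Theta(\sqrt{w})$ times in expectation.

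The walk in the example diffuses where it should drift, so we give it a drift. We cluster the network hierarchically. Whenever the walk enters a cluster, it draws one of a few slightly perturbed versions of its current flow, and follows that version until it leaves. The versions average to the current flow, so marginals are preserved. A perturbation may be negative on an arc, and so it can be found by an \emph{undirected} flow computation, although the walk only moves forward.

\subsection{Outline}

Section \ref{sec:applications} lists further applications and Section \ref{sec:related} reviews earlier work. Section \ref{sec:portfolios} derives Theorem \ref{thm:main} and Corollary \ref{cor:lp} from Theorem \ref{thm:rounding}, which is proved in Section \ref{sec:rounding}. Section \ref{sec:conclusion} concludes. The construction of the hierarchy and the proofs for Section \ref{sec:applications} are in the appendices.

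\section{Other Applications and Implications of Our Results}\label{sec:applications}

\textbf{Bus Routing.} Suppose that a bus must visit $n$ stops in a town with one-way streets. We are given $N$ nonnegative costs on the complete directed graph, each satisfying the directed triangle inequality, and $\D$ is the set of Hamiltonian cycles. {\it Theorem \ref{thm:main} and the portfolio of Corollary \ref{cor:lp} extend to this asymmetric traveling salesman problem, with $\Gamma = O(\log^{29}(nN))$} (Appendix \ref{app:applications}).

\textbf{Assignment to Facilities.} Suppose that a set of facilities is open, and that facility $f$ needs $b_f$ clients to break even. Assignments that meet these quotas are systems of arc-disjoint paths, one through each client. Facility $f$ has $b_f$ parallel arcs to $t$, and the remaining clients reach $t$ through a common overflow vertex of the appropriate out-degree. {\it Corollary \ref{cor:lp} gives $O(\log N)$ assignments that meet every quota and approximate every $L_p$ norm of the $N$ group costs.} The groups may overlap, and the costs need not form a metric.

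\textbf{Covering Routes.} In a directed acyclic graph, let each weighted group be served by a given set of arcs. We seek an $s$--$t$ path that serves the largest total weight. The recursive greedy algorithm \cite{CP05} gives a logarithmic ratio in quasi-polynomial time. {\it Theorem \ref{thm:rounding} gives ratio $O(\log^{24} m)$ in expectation, in polynomial time} (Appendix \ref{app:applications}).

\section{Related Work}\label{sec:related}

Portfolios extend the simultaneous approximations of Goel and Meyerson \cite{GM06}. The selection of $O(\log N)$ solutions for $L_p$ norms in Corollary \ref{cor:lp} follows \cite{GGKT08, GMS25}, and our contribution is the oracle. We reduce symmetric monotone norms to logarithmically many $\Top_\ell$ norms and enumerate their values as Chakrabarty and Swamy do \cite{CS19}.

For robust shortest path, minimizing $\sum_i h_i$ gives ratio $N$, and the flow relaxation gives ratio $\widetilde{O}(\sqrt{n})$ \cite{KZ18}. Li, Xu and Zhang \cite{LXZ24} obtained ratio $O(\log n \log N)$ in quasi-polynomial time. Makarychev, Ovsiankin and Tani \cite{MOT24} obtained similar results for $L_p$ norms. Both algorithms run in polynomial time on restricted classes such as series-parallel graphs. Bamas, Li and Rohwedder \cite{BLR25} gave a trade-off between time and ratio for general dynamic programs, and applied it to matchings. Our passage from one path to many by repeated augmentation is in the spirit of that application. On general graphs, these works use relaxations of quasi-polynomial size to reach a polylogarithmic ratio. We use only a flow and the cut constraints (\ref{eq:spread}).

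Several ingredients of our rounding come from other areas. The hierarchy is a variant of R\"acke's decomposition \cite{Rac02}. We build it from well-linked decompositions \cite{CKS05} by merging and splitting again, as in \cite{Chu12}. The perturbations are chosen with the potential argument from the cut-matching game of Khandekar, Rao and Vazirani \cite{KRV09}. The idea that a hidden label can replace diffusion by drift comes from lifted Markov chains \cite{DHN00, CLP99}. The new elements are the nested perturbations, which make the game playable in an acyclic network with no congestion, and the comparison between hitting probabilities and cuts in Lemma \ref{lem:hitting}.

\section{Portfolios}\label{sec:portfolios}

In this section we assume Theorem \ref{thm:rounding}. Let $\mathcal{L} = \{1, 2, 4, \ldots\} \cap [N]$. A \emph{profile} is a list $B = (B_\ell)_{\ell \in \mathcal{L}}$ of positive rationals with $B_{2\ell} \in \{B_\ell, 2B_\ell\}$. An arc set $F$ \emph{fits} $B$ if $\Top_\ell(\h(F)) \le B_\ell$ for all $\ell \in \mathcal{L}$. We identify $0/1$ flows with arc sets.

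\subsection{Augmenting Within a Profile}

\begin{lemma}\label{lem:augment}
Suppose that we are given a profile $B$ that some $F^* \in \D$ fits, and a $0/1$ $s$--$t$ flow $F$ of value $k - k'$, where $k' \ge 1$. In expected polynomial time and with probability at least $1/2$, we can find a $0/1$ flow $F'$ of value $k - k' + \lceil k'/12 \rceil$ such that $\Top_\ell(\h(F' \setminus F)) \le O(\log^{27}(mN)) \cdot B_\ell$ for all $\ell \in \mathcal{L}$.
\end{lemma}

\emph{Proof.} Form the residual graph of $F$. Give its reversed arcs cost zero, and delete each forward arc that has $h_i(e) > B_1$ for some $i$. The difference $F^* - F$ contains $k'$ arc-disjoint simple $s$--$t$ paths of this graph. Their total cost vector $H$ satisfies $H \le \h(F^*)$.

Make $n$ copies of the vertex set. Between consecutive copies, put a copy of each residual arc, and an arc of cost zero from $t$ to $t$. Keep only what lies on a path from the first copy of $s$ to the last copy of $t$, and add dangling arcs of cost zero. This gives a layered network $(V, E)$.

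\textbf{Relaxation.} Let $\tau_\ell = B_\ell/\ell$. We look for a unit flow $x$ and vectors $a^{i\ell}$, for $i \in [N]$ and $\ell \in \mathcal{L}$, that are spread for $x$ and satisfy
\begin{align*}
\textstyle\sum_{e \text{ a copy of } e_0} x_e &\le 1/k' && \text{for each residual arc } e_0, \\
\tau_\ell\, a^{i\ell}_e \le h_i(e)\, x_e, \qquad a^{i\ell}(V) &\le 1/k' && \text{for all } i, \ell, e, \\
\textstyle\sum_{i}\sum_e \big(h_i(e)\, x_e - \tau_\ell\, a^{i\ell}_e\big) &\le B_\ell/k' && \text{for all } \ell.
\end{align*}
This linear program is feasible. Let $x$ be the average of the $k'$ paths above, and put $a^{i\ell}_e = h_i(e) x_e/\max(\tau_\ell, H_i)$. Each path has $h_i$-cost at most $H_i$, so $a^{i\ell}$ is spread. The first two lines are immediate. The left side of the third equals $\sum_i (H_i - \tau_\ell)^+/k'$. Since $\Top_\ell(H) \le \ell\tau_\ell$, fewer than $\ell$ terms are nonzero, and so this is at most $B_\ell/k'$.

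The constraints (\ref{eq:spread}) can be separated by a minimum cut computation. Hence the ellipsoid method finds a solution in polynomial time.

\textbf{Rounding.} Let $x^0$ be the average of $|E|$ paths, one through each arc. Put $\varepsilon = 1/(16mnN)$, $\tilde{x} = (1-\varepsilon)x + \varepsilon x^0$, $M = |E|/\varepsilon$ and $\Lambda = \lceil \log_2 M \rceil = O(\log(mN))$. Theorem \ref{thm:rounding} applies to $\tilde{x}$, and each $(1-\varepsilon)a^{i\ell}$ is spread for $\tilde{x}$. Define
\[
c^{i\ell}_e = \tau_\ell (1-\varepsilon)\, a^{i\ell}_e/\tilde{x}_e \le h_i(e).
\]
By property 1, and because $k' \le m$, a sampled path $W$ uses any given residual arc with probability at most $2/k'$. It also satisfies
\[
\E\, c^{i\ell}(W) \le \frac{\tau_\ell}{k'}, \qquad
\E \sum_i (h_i - c^{i\ell})(W) \le \frac{B_\ell}{k'} + \varepsilon n N B_1 \le \frac{2B_\ell}{k'}.
\]

Draw $k'\Lambda$ independent paths. We use the Chernoff bound in the following form: a sum of independent $[0,1]$-valued variables whose mean is at most $2\Lambda$ exceeds $12\Lambda$ with probability at most $2^{-12\Lambda}$. With probability at least $1/2$, all of the following hold.
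\begin{enumerate}
\item[(a)] Every sampled path has $c^{i\ell}(W) \le 80\kappa\Lambda^2\tau_\ell$ for all $i, \ell$. This is property 3 with $j = 4\Lambda$, together with a union bound over at most $M^3$ events.
\item[(b)] For all $i, \ell$, the total $c^{i\ell}$-cost of the paths is at most $12\Lambda \cdot 80\kappa\Lambda^2\tau_\ell$. This is the Chernoff bound for the costs truncated at the bound in (a).
\item[(c)] For all $\ell$, the total of $\sum_i (h_i - c^{i\ell})$ over the paths is at most $16\Lambda^2 B_\ell$. This is Markov's inequality, since $|\mathcal{L}| \le \Lambda$.
\item[(d)] Each residual arc is used by at most $12\Lambda$ of the paths, again by the Chernoff bound.
\end{enumerate}
By (b) and (c), the total cost vector of the paths has $\Top_\ell$ norm $O(\kappa\Lambda^3) B_\ell$.

Shortcut each sample to a simple $s$--$t$ path of the residual graph. By (d), the union of these paths, with unit capacities, carries a fractional flow of value $k'/12$. It therefore carries an integral flow of value $\lceil k'/12 \rceil$. Augment $F$ along this flow. \qed

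\subsection{Portfolios for All Norms}

Start from $F = \emptyset$ and apply Lemma \ref{lem:augment} $O(\log m)$ times, until the value is $k$. Then discard any cycles. The conclusion of the lemma can be checked, so failed or overlong attempts can be repeated. This gives the following.

\begin{lemma}\label{lem:profile}
Given a profile $B$ that some member of $\D$ fits, we can find $F \in \D$ with $\Top_\ell(\h(F)) \le \Gamma_0 B_\ell$ for all $\ell \in \mathcal{L}$, where $\Gamma_0 = O(\log^{28}(mN))$. The algorithm runs in polynomial time and fails with exponentially small probability.
\end{lemma}

\emph{Proof of Theorem \ref{thm:main}.} If some solution uses only arcs whose costs are all zero, add one such solution to $P$. Next, run Lemma \ref{lem:profile} on every profile in which $B_1$ is an integer power of two that lies in $[c, 2mc]$ for some positive input cost $c$. Add every solution found to $P$. For each $B_1$ there are at most $N$ profiles, so this takes polynomial time.

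Let $F^* \in \D$ have $\h(F^*) \ne 0$. Rounding each $\Top_\ell(\h(F^*))$ up to a power of two gives one of these profiles. Let $F$ be the solution found for it. For $\ell' \in [N]$, choose $\ell \in \mathcal{L}$ with $\ell \le \ell' < 2\ell$. Then
\[
\Top_{\ell'}(\h(F)) \le 2\,\Top_{\ell}(\h(F)) \le 2\Gamma_0 B_\ell \le 4\Gamma_0\, \Top_{\ell'}(\h(F^*)).
\]
By Ky Fan's dominance theorem, domination in all $\Top_{\ell'}$ norms implies domination in all symmetric monotone norms (see \cite{GM06, CS19}). So the theorem holds with $\Gamma = 4\Gamma_0$. \qed

\emph{Proof of Corollary \ref{cor:lp}.} Let $q = \max(1, \lceil \log_2 N \rceil)$. For each $p'$ with $1/p' \in \{0, 1/q, \ldots, 1\}$, keep a member of $P$ of least $L_{p'}$ norm. For any $p$, one of these values satisfies $0 \le 1/p' - 1/p \le 1/q$. Then $\|\cdot\|_p \le \|\cdot\|_{p'} \le 2\|\cdot\|_p$, and the solution kept for $p'$ is $2\Gamma$-approximate for $L_p$. \qed

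\section{Oblivious Rounding of Flows}\label{sec:rounding}

We now prove Theorem \ref{thm:rounding}. Table \ref{tab:steps} lists the steps. Throughout,
\[
\Lambda = \lceil \log_2 M \rceil, \quad
J = \Big\lceil \frac{\Lambda}{\log_2 \Lambda} \Big\rceil, \quad
\alpha = \frac{1}{c_0\Lambda^2}, \quad
\beta = \frac{1}{2J}, \quad
R = \frac{6\Lambda}{\alpha}, \quad
T = \Big\lceil \frac{864\Lambda^2}{\alpha^2\beta^2} \Big\rceil,
\]
where $c_0$ is a large integer constant. Thus $J \le \Lambda$, $R = O(\Lambda^3)$ and $T = O(\Lambda^8)$. We will take $\kappa = 450(JRT)^2 = O(\Lambda^{24})$. The depth $J$ is chosen so that $(2T)^J = M^{O(1)}$.

\begin{table}[h]
\centering
\caption{The steps in the proof of Theorem \ref{thm:rounding}.}\label{tab:steps}
\begin{tabular}{|l|l|l|}
\hline
Step & Guarantee & Where \\ \hline
Cluster the network & boundaries are linked, and grow slowly & Lemma \ref{lem:hierarchy} \\
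Walk along perturbed flows & the marginals equal $x$ & Lemma \ref{lem:mass} \\
Choose the perturbations & entry--exit pairs form an expander & Lemma \ref{lem:expansion} \\
Sum over the levels & hitting probabilities are large & Lemma \ref{lem:hitting} \\
Apply this to the future cost & costs are concentrated & Section \ref{sec:tail} \\ \hline
\end{tabular}
\end{table}

\subsection{Finding a Hierarchy of Clusters}

For $S \subseteq V$, let $\partial S$ be the set of arcs, dangling ones included, that have exactly one end in $S$. Each is an \emph{entry arc} or an \emph{exit arc} of $S$. Let $u_S = x(\partial S)$. Every nonempty $S$ has $1/M \le u_S \le M$, and every spread $a$ has $a(S) \le u_S$.

For $X \subseteq S$, let $\out_S(X) = x(\partial S \cap \partial X)$. Let $x(X, S \setminus X)$ be the weight of the arcs between $X$ and $S \setminus X$, counted in both directions. We call $S$ \emph{linked} if
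\[
x(X, S \setminus X) \ge \alpha \cdot \min\{\out_S(X), \out_S(S \setminus X)\} \qquad \text{for all } X \subseteq S.
\]

\begin{lemma}\label{lem:hierarchy}
In polynomial time we can find partitions $\mathcal{P}_0, \ldots, \mathcal{P}_J$ of $V$, each refining the next, where $\mathcal{P}_0$ consists of singletons and $\mathcal{P}_J = \{V\}$. Call the members of $\mathcal{P}_j$ the clusters of level $j$, and call the members of $\mathcal{P}_{j-1}$ inside a cluster its children. Then:
\begin{enumerate}
\item Every cluster is linked.
\item If $X$ is a union of children of one cluster, then these children $C$ satisfy $\sum_C u_C \le 3\Lambda u_X$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:hierarchy}. Clusters of different levels are treated as distinct even if they are equal as sets.

Let $X$ be a union of children of $S$ with $\out_S(X) \le u_S/2$. Part 1 gives $u_X = x(X, S \setminus X) + \out_S(X) \le (2/\alpha)\, x(X, S \setminus X)$. Together with Part 2, this yields
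\begin{equation}\label{eq:children}
\sum_{\text{children } C \subseteq X} u_C \le R \cdot x(X, S \setminus X).
\end{equation}

\subsection{Walking Along Perturbed Flows}

Let $S$ be a cluster, and consider functions on the arcs with at least one end in $S$ that are conserved at every vertex of $S$. Such a function is a \emph{flow through $S$} if it is positive. It is a \emph{perturbation} if its absolute value is at most $x$ on every arc.

A \emph{router} for $(S, y)$, where $y$ is a flow through $S$, receives a walker on an entry arc and moves it until it reaches an exit arc. At level $0$ it needs no further data. At a higher level it consists of
\begin{itemize}
\item perturbations $\theta_1, \ldots, \theta_T$, which define a flow $y^\lambda = y \pm \beta\theta_r$ for each of the $2T$ \emph{labels} $\lambda = (r, \pm)$, and
\item a router for $(C, y^\lambda)$, for every child $C$ and every label $\lambda$.
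\end{itemize}
Algorithm \ref{alg:walk} describes how a router acts. The path $W$ is produced by a router for $(V, x)$, started on $\ein$. Every flow in the recursion differs from $x$ by at most $J$ terms $\pm\beta\theta$, so it lies between $x/2$ and $3x/2$.

\begin{algorithm}[h]
\caption{\textsc{Walk}$(S, y, e)$}\label{alg:walk}
\begin{algorithmic}[1]
\Statex \textbf{input}: a router for $(S, y)$ and an entry arc $e$ of $S$
\Statex \textbf{output}: an exit arc of $S$
\If{$S$ has level $0$}
\State \textbf{return} an exit arc $e'$, chosen with probability proportional to $y_{e'}$
\EndIf
\State draw a label $\lambda$ with probability $y^\lambda_e/(2T y_e)$
\While{$e$ is not an exit arc of $S$}
\State $e \gets \textsc{Walk}(C, y^\lambda, e)$, where $C$ is the child that contains the head of $e$
\EndWhile
\State \textbf{return} $e$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:mass}
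Suppose that mass $y_e$ is fed to a router for $(S, y)$ on each entry arc $e$. Then every arc $e$ with an end in $S$ carries mass $y_e$. At positive levels, the part of this mass that has label $\lambda$ is $y^\lambda_e/(2T)$.
\end{lemma}

\emph{Proof.} We use induction on the level. Level $0$ follows from conservation. At a higher level it suffices to prove the second claim, because the flows $y^\lambda$ average to $y$. On entry arcs it holds by the choice of the label.

For any other arc $e$ we use a second induction, on the layer of the tail of $e$. Let $C$ be the child containing this tail. The mass with label $\lambda$ on $e$ is a linear function of the masses with label $\lambda$ on the entry arcs of $C$ that come earlier than $e$. These masses agree with $y^\lambda/(2T)$. The first claim, applied to the router for $(C, y^\lambda)$, shows that the function has value $y^\lambda_e/(2T)$. \qed

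Applied to $(V, x)$, this proves property 1 of Theorem \ref{thm:rounding}.

For a router $I$ for $(S, y)$, let $Q_I(e, e')$ be $y_e$ times the probability that a walker entering on $e$ exits on $e'$. By Lemma \ref{lem:mass}, both marginals of $Q_I$ are given by $y$. For $f : \partial S \to \R$ define
\[
\En_I(f) = \sum_{e, e'} Q_I(e, e')\,(f(e) - f(e'))^2, \qquad
\Var_S(f) = \min_{\mu \in \R} \sum_{e \in \partial S} x_e\,(f(e) - \mu)^2.
\]

\subsection{Choosing the Perturbations}

\begin{lemma}\label{lem:expansion}
In expected polynomial time we can construct a router for $(V, x)$ in which every router $I$ of the recursion, with cluster $S$, satisfies $\Var_S(f) \le 2T^2\, \En_I(f)$ for all $f : \partial S \to \R$.
\end{lemma}

We have no control over how the children's routers pair entry arcs with exit arcs. The proof uses only the marginals of this pairing, and these we can steer.

\emph{Proof.} At level $0$, the entry and exit arcs are independent under $Q_I$. Let $\mu$ be the $y$-weighted mean of $f$ over the entry arcs. Then $\En_I(f) = \sum_{e \in \partial S} y_e (f(e) - \mu)^2 \ge \Var_S(f)/2$.

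At a higher level we choose $\theta_1, \ldots, \theta_T$ in rounds. In round $r$ we choose $\theta_r$, and then recursively build the children's routers for $y \pm \beta\theta_r$. Let $Q_r^{\pm}$ be defined like $Q_I$, but with the label fixed to $(r, \pm)$ and with entry masses $y \pm \beta\theta_r$. By Lemma \ref{lem:mass} its marginals are $y \pm \beta\theta_r$. Put
\[
Q_r = Q_r^+ + Q_r^-, \qquad \En_r(f) = \sum_{e, e'} Q_r(e, e')(f(e) - f(e'))^2, \qquad \text{so that} \quad \sum_r \En_r = 2T\,\En_I.
\]

In this proof, $\R^{\partial S}$ carries the inner product $\langle f, g \rangle = \sum_e x_e f(e) g(e)$, with norm $\|\cdot\|$. The marginals of $Q_r$ are $2y \le 3x$, so $\En_r(f) \le 6\|f\|^2$. Let $L_r$ be the self-adjoint operator with $\langle f, L_r f \rangle = \En_r(f)/6$. Its eigenvalues lie in $[0, 1]$. Let $\Pi$ be the projection onto the functions of mean zero, and define
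\[
Z_r = (1 - L_r) \cdots (1 - L_1)\,\Pi, \qquad \Phi_r = \sum_{b \in \partial S} \|Z_r \mathbf{1}_b\|^2.
\]
Note that $\Phi_0 \le u_S \le M$.

\textbf{A test function.} In round $r$, let $v_e = \big((Z_{r-1}\mathbf{1}_b)(e)\big)_{b \in \partial S}$. Then $\Phi_{r-1} = \sum_e x_e |v_e|^2$, where $|\cdot|$ is the Euclidean norm. Draw a uniformly random sign vector $\xi$, and put $f(e) = v_e \cdot \xi$. Since $f = Z_{r-1}\xi$, it has mean zero. Redraw $\xi$ until
\begin{equation}\label{eq:test}
\|f\|^2 \ge \Phi_{r-1}/2 \qquad \text{and} \qquad (f(e) - f(e'))^2 \le 16\Lambda\, |v_e - v_{e'}|^2 \quad \text{for all } e, e'.
\end{equation}
We have $\E\|f\|^2 = \Phi_{r-1}$ and $\E\|f\|^4 \le 3\Phi_{r-1}^2$. By the Paley--Zygmund inequality, the first condition holds with probability at least $1/12$. By Hoeffding's inequality, the second fails with probability at most $2M^2\exp(-8\Lambda) < 1/24$. So the expected number of draws is at most $24$.

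\textbf{The perturbation.} Let $\mu$ be an $x$-weighted median of $f$. Put $\chi_e = 1$ where $f(e) > \mu$ and $\chi_e = -1$ where $f(e) < \mu$. On the remaining arcs of $\partial S$, give $\chi$ a common value in $[-1, 1]$ so that $\sum_e x_e \chi_e = 0$. Set $\theta_r(e) = \alpha\chi_e x_e$ on exit arcs and $\theta_r(e) = -\alpha\chi_e x_e$ on entry arcs.

These values have zero net outflow from $S$. Hence their net outflow from any $X \subseteq S$ is, in absolute value, at most $\alpha\min\{\out_S(X), \out_S(S \setminus X)\} \le x(X, S \setminus X)$. By the max-flow min-cut theorem for undirected graphs, $\theta_r$ extends to a perturbation.

\textbf{Progress.} Let $\varphi = (f - \mu)\,|f - \mu|$. From the marginals of $Q_r^\pm$ we get
\[
\sum_{e, e'} (Q_r^+ - Q_r^-)(e, e')\,(\varphi(e') - \varphi(e)) = 2\alpha\beta \sum_e x_e \chi_e \varphi(e) = 2\alpha\beta\, \|f - \mu\|^2.
\]
On the other hand, $|\varphi(e') - \varphi(e)| \le |f(e') - f(e)| \cdot (|f(e) - \mu| + |f(e') - \mu|)$. By Cauchy--Schwarz, the left side is therefore at most $\sqrt{6\,\En_r(f)}\;\|f - \mu\|$. Hence
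\[
\En_r(f) \ge \tfrac{2}{3}\alpha^2\beta^2 \|f - \mu\|^2 \ge \tfrac{2}{3}\alpha^2\beta^2 \|f\|^2 \ge \tfrac{1}{3}\alpha^2\beta^2\, \Phi_{r-1}.
\]
Every $g$ satisfies $\|g\|^2 - \|(1 - L_r)g\|^2 \ge \langle g, L_r g \rangle$. Sum this over the functions $g = Z_{r-1}\mathbf{1}_b$ and use (\ref{eq:test}):
\[
\Phi_{r-1} - \Phi_r \ge \frac{1}{6}\sum_{e, e'} Q_r(e, e')\,|v_e - v_{e'}|^2 \ge \frac{\En_r(f)}{96\Lambda} \ge \frac{\alpha^2\beta^2}{288\Lambda}\,\Phi_{r-1}.
\]
By the choice of $T$, we obtain $\Phi_T \le M\exp(-3\Lambda) \le 1/(4M)$.

\textbf{Expansion guarantee.} Both sides of the claimed inequality are unchanged when a constant is added to the function. So let $g$ have mean zero. Since $x \ge 1/M$,
\[
\|Z_T g\| \le \sum_b |g(b)|\,\|Z_T\mathbf{1}_b\| \le \sqrt{M\Phi_T}\,\|g\| \le \|g\|/2.
\]
Also $g - Z_T g = \sum_r (1 - L_T)\cdots(1 - L_{r+1})L_r g$. It follows that
\[
\|g\|/2 \le \sum_r \|L_r g\| \le \sum_r \sqrt{\En_r(g)/6} \le \sqrt{T^2\,\En_I(g)/3}.
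\]
Thus $\Var_S(g) = \|g\|^2 \le 2T^2\En_I(g)$.

\textbf{Running time.} There are at most $(J+1)M(2T)^J = M^{O(1)}$ routers, and each is built once. A finished router is an acyclic Markov chain of polynomial size, so $Q_r^\pm$ can be computed exactly by forward propagation. The perturbation $\theta_r$ comes from a flow problem whose data depend only on $x$, $\alpha$ and the signs of $f - \mu$. So bit sizes do not compound along the recursion. \qed

\subsection{Bounding Hitting Probabilities}

Let $\ein = e_0, e_1, \ldots$ be the arcs of $W$. The \emph{state} $z_t$ consists of $e_t$ and the current labels of the clusters that contain both ends of $e_t$. A cluster draws a fresh label each time it is entered, so $(z_t)$ is a Markov chain. The following lemma is the core of the argument.

\begin{lemma}\label{lem:hitting}
Let $a$ be spread and let $c_e = a_e/x_e$. For every set $U$ of states,
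\[
\E \sum_t c_{e_t}\mathbf{1}[z_t \in U] \le \kappa \cdot \Pr[\text{the walk visits } U].
\]
\end{lemma}

\emph{Proof.} Let $f(z)$ be the probability that the chain, started in $z$, visits $U$. Let $p = f(z_0)$, and note that $f = 1$ on $U$. We show that $f$ varies little on the boundary of a typical cluster, and deduce that its mean changes little from a cluster to its parent.

A router $I$ of level $j$ is specified by its cluster $C_I$ and by one label for each of the $J - j$ proper ancestors of $C_I$. Let $y^I$ be its flow, and let $\omega_I = (2T)^{-(J-j)}$. Applying Lemma \ref{lem:mass} from the top level down shows that the walk enters $I$ on $e$ with probability $\omega_I y^I_e$. So it makes a pass through $I$ from $e$ to $e'$ with probability $\omega_I Q_I(e, e')$.

When the walk enters or exits $I$ on an arc $e$, its state is determined by $I$ and $e$. Hence $f$ induces a function $f_I$ on $\partial C_I$. Let $m_I$ be the $x$-weighted mean of $f_I$, and let $V_I = \Var_{C_I}(f_I)$. Summing over the routers of level $j$, define
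\[
\mathcal{V}_j = \sum_I \omega_I V_I, \qquad A_j = \sum_I \omega_I\, a(C_I)\, m_I^2.
\]

\textbf{Step 1: variation within a level.} The process $f(z_t)$ is a supermartingale with values in $[0, 1]$. Observe it at the successive times at which $e_t$ lies on the boundary of a cluster of level $j$, and keep it constant after the walk ends. These are stopping times, so we obtain a supermartingale $Y_0 = p, Y_1, \ldots, Y_M$. We have
\[
(Y_{i+1} - Y_i)^2 = Y_{i+1}^2 - Y_i^2 + 2Y_i(Y_i - Y_{i+1}), \qquad \E[Y_i(Y_i - Y_{i+1})] \le \E[Y_i - Y_{i+1}].
\]
Consecutive observations are the two ends of a pass through a router of level $j$. Therefore
\[
\sum_I \omega_I\, \En_I(f_I) = \E\sum_i (Y_{i+1} - Y_i)^2 \le \E\, Y_M^2 + 2(p - \E\, Y_M) \le 2p.
\]
By Lemma \ref{lem:expansion},
\begin{equation}\label{eq:variation}
\mathcal{V}_j \le 4T^2 p \qquad \text{for every level } j.
\end{equation}

\textbf{Step 2: from children to their parent.} Fix a router $I$ with a cluster $S$ of positive level, and fix one of its labels. For each child $C$, write $f_C$, $m_C$ and $V_C$ for the data of its router under this label. Let $\Sigma = \sum_C V_C$. If an arc $e$ joins two children $C$ and $C'$, then $f_C(e) = f_{C'}(e)$, because both refer to the same state. In the same way, $f_C(e) = f_I(e)$ for $e \in \partial C \cap \partial S$. We claim that
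\begin{equation}\label{eq:parent}
\sum_C a(C)\,(m_C - m_I)^2 \le 28R^2\,\Sigma.
\end{equation}

For an arc $e$ joining $C$ and $C'$, we have $(m_C - m_{C'})^2 \le 2(f_C(e) - m_C)^2 + 2(f_{C'}(e) - m_{C'})^2$. Summing over all arcs between children gives $\sum_e x_e (m_C - m_{C'})^2 \le 2\Sigma$.

Let $\mu$ be a median of the numbers $m_C$ with respect to the weights $\out_S(C)$, and let $\psi_C = (m_C - \mu)|m_C - \mu|$. For $\rho > 0$, inequality (\ref{eq:children}) applies to the union of the children with $\psi_C > \rho$. It also applies to the union of those with $\psi_C < -\rho$. Integrate over $\rho$ and use Cauchy--Schwarz:
\[
\sum_C u_C (m_C - \mu)^2 \le R \sum_e x_e |\psi_C - \psi_{C'}| \le R\,\sqrt{2\Sigma}\,\Big(2\sum_C u_C (m_C - \mu)^2\Big)^{1/2}.
\]
Thus $\sum_C u_C (m_C - \mu)^2 \le 4R^2\Sigma$. By Jensen's inequality,
\[
u_S (m_I - \mu)^2 \le \sum_{e \in \partial S} x_e (f_I(e) - \mu)^2 \le 2\Sigma + 2\sum_C u_C (m_C - \mu)^2 \le 10R^2\Sigma.
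\]
Because $a$ is spread, $a(C) \le u_C$ and $\sum_C a(C) = a(S) \le u_S$. So the left side of (\ref{eq:parent}) is at most $2 \cdot 4R^2\Sigma + 2 \cdot 10R^2\Sigma$, as claimed.

\textbf{Step 3: summing over the levels.} If each mean in $A_j$ is replaced by the mean of the parent router, the result is exactly $A_{j+1}$. Minkowski's inequality, (\ref{eq:parent}) and (\ref{eq:variation}) therefore give
\[
\sqrt{A_j} \le \sqrt{A_{j+1}} + \sqrt{28R^2\mathcal{V}_j} \le \sqrt{A_{j+1}} + 11RT\sqrt{p}.
\]
So the losses at different levels add rather than multiply.

At the top level, $a(V) \le 1$, and the mean is the average of $f$ over the first and last states. Every walk reaches the last state, so both values are at most $p$. Hence $A_J \le p$, and $A_0 \le (12JRT)^2 p$.

Finally, charge each arc to the router of level $0$ that it enters. Since $y^I \le 3x/2$ and $a \le x$,
\[
\E\sum_t c_{e_t}\mathbf{1}[z_t \in U] \le \frac{3}{2}\sum_{I \text{ of level } 0} \omega_I \sum_{e \text{ entering } C_I} a_e f_I(e)^2 \le 3\mathcal{V}_0 + 3A_0 \le \kappa p.
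\]
This proves the lemma. \qed

\subsection{Concentration}\label{sec:tail}

\emph{Proof of Theorem \ref{thm:rounding}.} Use the router from Lemma \ref{lem:expansion}. Property 1 is Lemma \ref{lem:mass}. Property 2 is Lemma \ref{lem:hitting}, applied to the set of states whose arc lies in the support of $a$.

For property 3, let $c_e = a_e/x_e \le 1$. Let $g(z)$ be the expected $c$-cost of the walk from state $z$ onward, including the current arc. For $b \ge 0$, let $U_b = \{z : g(z) > b\}$, and let $p_b$ be the probability of visiting $U_b$. The last state has $g = 0$, so it lies in no $U_b$.

Start the walk in a state of $U_{b + 2\kappa}$, and stop it at the first state outside $U_b$. At that state $g \le b$. So the expected cost paid before stopping is at least $2\kappa$, and all of it is paid in $U_b$. Apply this at the first visit to $U_{b+2\kappa}$, and use Lemma \ref{lem:hitting}:
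\[
2\kappa\, p_{b + 2\kappa} \le \E\sum_t c_{e_t}\mathbf{1}[z_t \in U_b] \le \kappa\, p_b.
\]
Hence $p_b \le 2^{-j}$ for $b = 2\kappa j$.

For this $b$, cut the walk into phases, ending a phase as soon as its cost reaches $2b$. Each phase costs less than $2b + 1$. By Markov's inequality, a phase that starts outside $U_b$ is completed with conditional probability at most $1/2$. So the probability of completing $j$ phases without visiting $U_b$ is at most $2^{-j}$. A walk of cost at least $5\kappa j^2 \ge j(2b + 1)$ completes $j$ phases, and this has probability at most $2^{-j} + p_b \le 2^{1-j}$. \qed

\section{Conclusion}\label{sec:conclusion}

We gave polynomial-time polylogarithmic approximations for paths, bipartite matchings and asymmetric tours, under any symmetric monotone norm of any number of linear objectives. These supply the oracles that portfolio constructions need for these problems. All of them rest on one fact: a flow has an efficiently samplable decomposition into paths that is good, up to logarithms, for every cost satisfying the cut constraints (\ref{eq:spread}).

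The exponent in our ratio is large, and we do not know whether polynomial time can match the $O(\log n \log N)$ ratio of \cite{LXZ24}. The augmentation argument does not cover perfect matchings in non-bipartite graphs. Our perturbations also rely on flow conservation, so the method does not apply as it stands to branching solutions such as directed Steiner trees.

\begin{thebibliography}{99}\small
\bibitem{BLR25} \'E. Bamas, S. Li and L. Rohwedder. Randomized rounding over dynamic programs. arXiv preprint, 2025.
\bibitem{CS19} D. Chakrabarty and C. Swamy. Approximation algorithms for minimum norm and ordered optimization problems. \emph{STOC}, 2019.
\bibitem{CKS05} C. Chekuri, S. Khanna and F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. \emph{STOC}, 2005.
\bibitem{CP05} C. Chekuri and M. P\'al. A recursive greedy algorithm for walks in directed graphs. \emph{FOCS}, 2005.
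\bibitem{CLP99} F. Chen, L. Lov\'asz and I. Pak. Lifting Markov chains to speed up mixing. \emph{STOC}, 1999.
\bibitem{Chu12} J. Chuzhoy. Routing in undirected graphs with constant congestion. \emph{STOC}, 2012.
\bibitem{DHN00} P. Diaconis, S. Holmes and R. M. Neal. Analysis of a nonreversible Markov chain sampler. \emph{Annals of Applied Probability} 10(3), 2000.
\bibitem{FGM82} A. Frieze, G. Galbiati and F. Maffioli. On the worst-case performance of some algorithms for the asymmetric traveling salesman problem. \emph{Networks} 12, 1982.
\bibitem{GM06} A. Goel and A. Meyerson. Simultaneous optimization via approximate majorization for concave profits or convex costs. \emph{Algorithmica} 44, 2006.
\bibitem{GGKT08} D. Golovin, A. Gupta, A. Kumar and K. Tangwongsan. All-norms and all-$L_p$-norms approximation algorithms. \emph{FSTTCS}, 2008.
\bibitem{GMS25} S. Gupta, J. Moondra and M. Singh. Provably small portfolios for multiobjective optimization with application to subsidized facility location. arXiv:2510.20555, 2025.
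\bibitem{KZ09} A. Kasperski and P. Zieli\'nski. On the approximability of minmax (regret) network optimization problems. \emph{Information Processing Letters} 109(5), 2009.
\bibitem{KZ18} A. Kasperski and P. Zieli\'nski. Approximating some network problems with scenarios. arXiv preprint, 2018.
\bibitem{KRV09} R. Khandekar, S. Rao and U. Vazirani. Graph partitioning using single commodity flows. \emph{Journal of the ACM} 56(4), 2009.
\bibitem{LR99} T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{Journal of the ACM} 46(6), 1999.
\bibitem{LXZ24} S. Li, C. Xu and R. Zhang. Polylogarithmic approximations for robust $s$-$t$ path. \emph{ICALP}, 2024.
\bibitem{MOT24} Y. Makarychev, M. Ovsiankin and E. Tani. Approximation algorithms for $\ell_p$-shortest path and $\ell_p$-network design problems. \emph{ICALP}, 2024.
\bibitem{PY00} C. H. Papadimitriou and M. Yannakakis. On the approximability of trade-offs and optimal access of web sources. \emph{FOCS}, 2000.
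\bibitem{Rac02} H. R\"acke. Minimizing congestion in general networks. \emph{FOCS}, 2002.
\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:hierarchy}}\label{app:hierarchy}

We use the theorem of Leighton and Rao \cite{LR99} in its form with vertex weights. In an undirected graph on at most $M$ vertices, with edge weights $x$ and vertex weights $\pi \ge 0$, a cut that minimizes $x(X, \overline{X})/\min\{\pi(X), \pi(\overline{X})\}$ up to a factor $O(\log M)$ can be found in polynomial time.

\begin{lemma}\label{lem:linked}
Any nonempty $X \subseteq V$ can be partitioned in polynomial time into linked sets $Y$ with $\sum_Y u_Y \le 2u_X$.
\end{lemma}

\emph{Proof.} Let $\gamma = 1/(2\Lambda)$, and start with the single part $X$. Run the Leighton--Rao algorithm on each current part $Y$, ignoring directions and using the vertex weights $\out_Y$. Split $Y$ if the cut found has ratio at most $\gamma/8$. When no part is split, all parts are linked, provided that $c_0$ is large enough.

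We claim that $\sum_Y u_Y^{1+\gamma}$ never increases. Suppose that a part with $u_Y = u$ is split. Let the two sides have $\out_Y$-weights $p \le q$, where $p + q = u$, and let the cut have weight $w \le \gamma p/8$. The new boundaries are $p + w \le 3u/4$ and $q + w \le u$. Since $(3/4)^\gamma \le 1 - \gamma/4$,
\[
(p + w)^{1+\gamma} + (q + w)^{1+\gamma} \le u^\gamma\big((1 - \gamma/4)\,p + q + 2w\big) \le u^{1+\gamma}.
\]
Every final part has $u_Y \ge 1/M$, and $u_X \le M$. Therefore $\sum_Y u_Y \le M^\gamma u_X^{1+\gamma} \le M^{2\gamma}u_X \le 2u_X$. \qed

\emph{Proof of Lemma \ref{lem:hierarchy}.} Divide the layers into nested \emph{$j$-blocks} of $\Lambda^j$ consecutive layers, where the last block may be shorter. Since $\Lambda^J \ge M$, there is a single $J$-block. We work from the top down, and keep each cluster of level $j$ inside one $j$-block. The set $V$ is linked, because every cut that separates the first vertex from the last has weight at least $1$.

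Let $S$ be a cluster of level $j \ge 1$. To \emph{decompose} a set $X \subseteq S$, intersect it with the $(j-1)$-blocks, and apply Lemma \ref{lem:linked} to each nonempty piece. To bound the resulting boundary, write $x$ as a mixture of paths. The boundary of a set is twice the expected number of maximal subpaths inside it. The blocks cut each maximal subpath inside $X$ into at most $\Lambda$ pieces. So the parts have total boundary at most $2\Lambda u_X$.

Begin by decomposing $S$. While some union $X$ of the current parts satisfies $\sum_{C \subseteq X} u_C > 3\Lambda u_X$, discard those parts and decompose $X$. Such a union can be found by a minimum cut computation, since $3\Lambda u_X - \sum_{C \subseteq X} u_C$ is a cut function minus an additive function.

Each replacement lowers the total boundary of the parts by at least $\Lambda u_X \ge 1/M$. This total is never more than $2M$, so there are at most $2M^2$ replacements. The final parts are the children of $S$, and they have both properties in the lemma.

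Finally, a cluster of level $0$ lies in a single layer, so it contains no arc. It is linked, and each of its vertices has positive boundary. Hence it is a singleton. \qed

\section{Omitted Proofs for Other Applications}\label{app:applications}

\textbf{Asymmetric tours.} We use repeated cycle covers \cite{FGM82}. If some tour has all costs zero, then by the triangle inequality so does every tour. Otherwise, enumerate profiles as in the proof of Theorem \ref{thm:main}, and let $B$ be the rounded profile of a tour $F^*$.

For any set $X$ of at least two stops, shortcutting $F^*$ gives a cycle cover of $X$ that fits $B$. Cycle covers without loops are perfect matchings in a bipartite graph. So Lemma \ref{lem:profile} finds a cycle cover of $X$ whose $\Top_\ell$ norms are at most $\Gamma_0 B_\ell$.

Start with all stops, keep one stop from each cycle, and repeat until one stop remains. This takes at most $\log_2 n$ rounds. The union of the covers is connected and Eulerian, and shortcutting it to a tour increases no objective. The tour has $\Top_\ell$ norm at most $\Gamma_0 B_\ell \log_2 n$ for each $\ell \in \mathcal{L}$. The rest of the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:lp} is unchanged. \qed

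\textbf{Covering routes.} Let group $i$ have weight $w_i \ge 0$ and be served by the arc set $U_i$. Expand the acyclic graph into a layered network as in Lemma \ref{lem:augment}. Maximize $\sum_i w_i\, a^i(V)$ over unit flows $x$ and vectors $a^i$ that are spread for $x$ and supported on the copies of $U_i$. The value is at least the optimum $\mathrm{OPT}$. Indeed, we may take $x$ to be an optimal path, and let $a^i$ indicate its first arc in $U_i$, if there is one.

Apply Theorem \ref{thm:rounding} to $(x + x^0)/2$, with $x^0$ as in Lemma \ref{lem:augment} and $M = 16|E|$. Each $a^i/2$ is spread for this flow. By property 2, the expected weight served is at least $\mathrm{OPT}/(2\kappa)$, and $\kappa = O(\log^{24} m)$. \qed

\end{document}
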